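\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newenvironment{result}[1]{\par\medskip\noindent\textsc{#1.}\ \itshape}{\par\medskip}

\title{The Critical Probability of a Manifold:\\ Shores, Layers, and Fins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The critical probability of an open manifold is the supremum of the site percolation thresholds of its nonamenable triangulations of bounded degree. We prove that it equals $1/2$ for $\R^d$, in every dimension $d\ge2$, and more generally for every smooth open $d$-manifold with finitely generated homology. For an arbitrary open surface, it equals $1/2$ if there is an isolated planar end, and $1$ otherwise.
\end{abstract}

{\small\noindent\textbf{Keywords.} Site percolation, triangulations, Cheeger constant, duality, ends of manifolds, sprinkling.}

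\section{Introduction}

In site percolation, each vertex of an infinite graph $G$ is open with probability $p$, independently of the others. The \emph{critical probability}, $p_c(G)$, is the threshold above which the open vertices form an infinite cluster. Benjamini and Schramm \cite{BeSc96} proved $p_c(G)\le 1/(1+h(G))$, in which $h(G)$ is the Cheeger constant. Every \emph{nonamenable} graph, meaning one with $h(G)>0$, therefore has $p_c(G)<1$. Subdivided trees show that the threshold can nevertheless be arbitrarily close to $1$.

Topology may prevent this. For an open manifold $M$, define
\[
 p_c(M)=\sup p_c(G),
\]
where $G$ ranges over the graphs of all nonamenable triangulations of $M$ with bounded degree. Neither the degree bound nor the Cheeger constant is fixed. The problem of evaluating $p_c(M)$ goes back to \cite{BeSc96}, and its first instance beyond the plane is to decide whether $p_c(\R^3)<1$. Some isoperimetric assumption is needed, since $\R^d$ can be triangulated as a capped cylinder, which has threshold $1$.

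The plane is well understood. Haslegrave and Panagiotis \cite{HaPa21} bounded the threshold under degree conditions, and Peled \cite{Pel20} found a universal bound below $1$ for transient plane triangulations of bounded degree. The recent preprint \cite{Pla26} proves the conjecture from \cite{BeSc96} that every nonamenable plane triangulation of bounded degree has $p_c<1/2$. In higher dimensions, Georgakopoulos and Panagiotis \cite{GePa18} obtained $p_c\le1/2$ for homogeneous triangulated graphs, such as $\Z^d$ with diagonals. They use the exponential decay of subcritical clusters, which is not available without symmetry. Bounds for general graphs, as in \cite{BeSc96,EST24}, degenerate with the isoperimetric or electrical constants. We know of no earlier bound below $1$ on $p_c(\R^d)$ for any $d\ge3$.

We prove that
\[
 p_c(\R^d)=\tfrac12 \quad\text{for every } d\ge2,
\]
as a consequence of two general results. The first says that a nonamenable simplicial complex of bounded degree has $p_c\le1/2$ if its first cohomology with compact supports has finite rank. We refer to it as the Upper Bound Theorem. Its proof uses neither planarity nor symmetry. The second says that $p_c(M)\ge1/2$ for every open manifold of dimension at least $2$ that has a triangulation of bounded degree. We refer to it as the Lower Bound Theorem. It may be unexpected, because familiar triangulations of $\R^d$ percolate more easily as $d$ grows. The two bounds meet for all smooth open manifolds with finitely generated homology, including the interiors of compact manifolds and the contractible ones. Our third result, the Surface Theorem, determines $p_c(M)$ for all open surfaces and shows that the finiteness assumption cannot be dropped.

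\paragraph{Outline.}
Section \ref{sec:perc} collects the background. Sections \ref{sec:shores} and \ref{sec:growth} prove the upper bound, and Sections \ref{sec:layers} and \ref{sec:fins} prove the lower bound. Section \ref{sec:surfaces} treats surfaces, and Section \ref{sec:disc} lists open questions.

\section{Percolation}\label{sec:perc}

We fix the notation and recall two classical facts. A general reference is \cite{LyPe16}.

\paragraph{Background.}
All graphs are locally finite, and a simplicial complex inherits the terminology of its graph of vertices and edges. For a set $S$ of vertices, $\partial S$ consists of the vertices outside $S$ with a neighbor in $S$. The \emph{Cheeger constant}, $h$, is the infimum of $|\partial S|/|S|$ over all finite non-empty $S$. The threshold $p_c$ is the infimum of all $p$ for which an infinite open cluster exists with positive probability. We will use twice that removing finitely many vertices from an infinite connected graph leaves an infinite component.

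The first fact is the inequality of Harris \cite{Har60}: the probability that several decreasing events all occur is at least the product of their probabilities. The second is due to Kesten \cite{Kes82}: for $p<1/2$, the probability that an open path in the triangular lattice leads from a given vertex to distance $r$ decays exponentially in $r$.

\paragraph{Manifolds.}
An \emph{open manifold} is connected, non-compact, and without boundary. A \emph{triangulation} is a simplicial complex homeomorphic to it. Every smooth manifold has a complete metric of bounded geometry \cite{Gre78} and hence a triangulation of bounded degree \cite{Bow}.

Homology and cohomology have coefficients in $\Z_2$. For a locally finite complex $K$, the group $H^1_c(K)$ consists of the finitely supported $1$-cocycles modulo the coboundaries of finitely supported $0$-cochains. For a $d$-manifold $U$ without boundary, Poincar\'e duality gives $H^1_c(U)\simeq H_{d-1}(U)$; see \cite{Hat02}.

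We say that an open $d$-manifold $M$ has a \emph{plain end} if there is a compact set $Q$, possibly empty, such that $M-Q$ has a component $U$ with non-compact closure and with $H_{d-1}(U)$ of finite rank. In particular, this holds if $H_{d-1}(M)$ has finite rank.

\section{Shores}\label{sec:shores}

This section is deterministic. We surround a finite piece of land by black and white clusters, remove these clusters from the outside in, and follow the shore as it recedes. Throughout, $K$ is an infinite connected simplicial complex with degrees at most $D$, Cheeger constant $h>0$, and $H^1_c(K)$ of finite rank. We set
\[
 \alpha=h/D\le1,\qquad \beta=1+\operatorname{rank}H^1_c(K).
\]

\paragraph{Islands.}
An \emph{island} is a finite, non-empty, connected set of vertices whose complement has only infinite components. To \emph{fill} a finite connected set $B$ means to add the finite components of its complement. The result is an island, $\widehat B$, which grows monotonically with $B$. Every edge that leaves $\widehat B$ has its inner endpoint in $B$.

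A triangle contains either none or two of the edges that leave a given island. Sharing a triangle generates an equivalence relation on these edges, and we call its classes the \emph{shores} of the island. For a sphere divided into land and water, the shore is described by Alexander duality and the Mayer--Vietoris sequence; see \cite{EdKe12}, whose vocabulary we use. We need the following variant, which is a form of the known connectivity of minimal cutsets \cite{BaBe99,Tim13}.

\begin{result}{Shore Lemma}
Every island has at most $\beta$ shores.
\end{result}
\begin{proof}
The shores of an island $A$ are finitely supported $1$-cocycles with disjoint supports. Suppose a sum of shores is the coboundary of a finitely supported $0$-cochain, $\varphi$. Then $\varphi$ is constant on $A$ and on each component of the complement. These components are infinite, so $\varphi$ vanishes on them. Hence the sum contains no shore or all of them. The map from the span of the shores to $H^1_c(K)$ thus has a kernel of rank at most $1$.
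\end{proof}

\paragraph{Coastal clusters.}
Fix an island $A$ and color the vertices outside $A$ black and white, in any way. A \emph{coastal cluster} is a maximal connected set of vertices of one color that meets $\partial A$. Its number of \emph{contacts} is $a(C)=|C\cap\partial A|$. Let $W$ be a set of coastal clusters that includes all the infinite ones, and write $a(W)=\sum_{C\in W}a(C)$. Let $A_W$ be the island obtained by adding to $A$ all coastal clusters not in $W$ and filling the result. A coastal cluster $C\notin W$ is \emph{exposed} by $W$ if it contains the inner endpoint of an edge that leaves $A_W$.

\begin{result}{Exposure Lemma}
The set $W$ exposes at most $\beta+D\,a(W)$ coastal clusters.
\end{result}
\begin{proof}
Let $C$ be exposed, and take a shore of $A_W$ with an inner endpoint in $C$. By the Shore Lemma, at most $\beta$ clusters contain all inner endpoints of some shore. If $C$ is not one of them, then there is a triangle $uu'v$ with $u\in C$, $u'\in A_W-C$, and $v\notin A_W$.

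The vertex $u'$ belongs to $A$ or to another coastal cluster $C'\notin W$. In the latter case, $u$ and $u'$ have different colors. Then $v$ shares the color of one of them and belongs to $C$ or $C'$, which contradicts $v\notin A_W$. Hence $u'\in A$ and $v\in\partial A$. Since $v\notin A_W$, it is a contact of a cluster in $W$. Each such contact is adjacent to at most $D$ clusters.
\end{proof}

\paragraph{Weights.}
Write $n=|A|$ and $s=s(n)=\lceil(\log n)^2\rceil$. The \emph{weight} of a coastal cluster is
\[
 w(C)=\min\{|C|,n\}\cdot\min\{a(C)/s,\,1\}.
\]
The second factor is, up to a constant, the chance that a random sample of density $1/s$ in $\partial A$ meets $C$.

\begin{result}{Weight Lemma}
If $n$ is sufficiently large in terms of $D$, $\alpha$, and $\beta$, then for every coloring the coastal clusters have total weight at least $\alpha n/3$.
\end{result}
\begin{proof}
Suppose the total weight is less than $\alpha n/3$. Call a coastal cluster \emph{heavy} if $a(C)\ge s$, and \emph{light} otherwise. The heavy clusters then have fewer than $\alpha n/3$ vertices in total. Let $W_0$ consist of the light clusters with at least $n$ vertices. Each has weight at least $n/s$, so $|W_0|<s$. Note that $W_0$ includes all infinite coastal clusters. We obtain $W_{i+1}$ by adding to $W_i$ the light clusters it exposes.

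Since $a(W_i)\le s|W_i|$, the Exposure Lemma gives $|W_{i+1}|\le(Ds+1)|W_i|+\beta$, and therefore
\[
 |W_i|+\beta\le(s+\beta)(Ds+2)^i .
\]
Let $\ell$ be the smallest integer with $(1+\alpha/3)^\ell\ge s+1$. Then $\ell=O(\log\log n)$, so for $i\le\ell$ the right-hand side is at most $\exp(O((\log\log n)^2))$. For large $n$, this implies
\begin{equation}\label{eq:few}
 D\,a(W_i)\le\alpha n/3\qquad\text{for }0\le i\le\ell .
\end{equation}

Let $S_i$ be the total size of the clusters in $W_{i+1}-W_i$, and set $V_i=n+S_i+\dots+S_{\ell-1}$, so that $V_\ell=n$. The island $A_{W_i}$ has at least $V_i$ vertices. By the isoperimetric inequality, at least $\alpha V_i$ of them have a neighbor outside $A_{W_i}$. These are of three kinds. Those in $A$ are adjacent to a contact of a cluster in $W_i$, so there are at most $\alpha n/3$ of them, by \eqref{eq:few}. Fewer than $\alpha n/3$ lie in heavy clusters. The others lie in exposed light clusters, so there are at most $S_i$ of them. For $i<\ell$, we get
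\[
 S_i\ge\alpha V_i-2\alpha n/3\ge\alpha V_{i+1}/3 .
\]
Hence $V_i\ge(1+\alpha/3)V_{i+1}$, and $V_0\ge(s+1)n$.

It follows that the clusters in $W_\ell-W_0$ have at least $sn$ vertices in total. Each has fewer than $n$ vertices and at least one contact, so $w(C)\ge|C|/s$. Their total weight is at least $n$, which is a contradiction.
\end{proof}

\section{Growth}\label{sec:growth}

This section turns the Weight Lemma into our first result. We alternate between exploring a cluster and opening a few extra vertices. This is the sprinkling method of \cite{ACCFR83}; see \cite{BNP11} for a use on nonamenable graphs. Here, multiplying the size of an island by a constant will cost an increase of only $O(1/\log^2 n)$ in $p$, and these costs are summable.

\begin{result}{Upper Bound Theorem}
Let $K$ be an infinite, connected, nonamenable simplicial complex of bounded degree such that $H^1_c(K)$ has finite rank. Then $p_c(K)\le1/2$.
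\end{result}
\begin{proof}
Color the vertices black and white by independent fair coins. Give each ordered pair $(u,v)$ of adjacent vertices an independent Poisson clock of rate $1$. A vertex $u$ is \emph{open at time} $t$ if it is black or if one of the clocks $(u,v)$ has rung by time $t$. For fixed $t$, these events are independent, and each has probability at most $1/2+Dt$.

We construct connected sets $O_0\subseteq O_1\subseteq\dots$ and times $0=t_0<t_1<\dots$. The first set, $O_0$, is any connected set of $n_0$ vertices, with $n_0$ large. If $O_k$ is infinite, we stop. Otherwise, let $A_k$ be the island obtained by filling $O_k\cup\partial O_k$. We maintain two invariants:
\begin{itemize}
\item the vertices in $O_k-O_0$ are open at time $t_k$;
\item we have inspected colors only inside $A_k$, and clocks only up to time $t_k$.
\end{itemize}
In round $k$, let $n=|A_k|$ and $t_{k+1}=t_k+1/s(n)$. Every $x\in\partial A_k$ has a neighbor $g(x)\in\partial O_k$. We \emph{mark} $x$ if the clock $(g(x),x)$ rings during $(t_k,t_{k+1}]$. To get $O_{k+1}$, we add to $O_k$ the vertices $g(x)$, for all marked $x$, and all black coastal clusters of $A_k$ that contain a marked vertex. This set is connected. To find it, we inspect the colors of the marked vertices, of the added clusters, and of their neighbors. All of them belong to $O_{k+1}\cup\partial O_{k+1}$, so both invariants persist.

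Now condition on the history before round $k$. The colors outside $A_k$ are still independent and fair. The marks are independent of each other and of the colors, and each has probability $1-e^{-1/s}$. By the Weight Lemma and the symmetry between the colors, the black coastal clusters have total weight at least $\alpha n/6$, with probability at least $1/2$. Fix such a coloring, and let $Y$ be the sum of $\min\{|C|,n\}$ over the black coastal clusters that contain a mark. A cluster contains a mark with probability $1-e^{-a(C)/s}\ge\frac12\min\{a(C)/s,1\}$, so $Y$ has mean $\mu\ge\alpha n/12$. Being a sum of independent terms in $[0,n]$, it has variance at most $n\mu$. The Paley--Zygmund inequality gives
\[
 \operatorname{Prob}[Y\ge\mu/2]\ \ge\ \frac{\mu}{4(\mu+n)}\ \ge\ \frac{\alpha}{52}.
\]
Set $\lambda=1+\alpha/24$. Whatever the history, it follows that with probability at least $\alpha/104$, either $O_{k+1}$ is infinite or $|A_{k+1}|\ge\lambda|A_k|$.

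The islands never shrink, so the union of the $O_k$ is almost surely infinite. Moreover, the expected number of rounds with $\lambda^jn_0\le|A_k|<\lambda^{j+1}n_0$ is at most $104/\alpha$. The expected total duration of all rounds is therefore at most
\[
 \frac{104}{\alpha}\sum_{j\ge0}\frac1{(\log n_0+j\log\lambda)^2},
\]
which tends to $0$ as $n_0\to\infty$. Given $\varepsilon>0$, choose $n_0$ so that this is less than $\varepsilon$. With positive probability, all vertices of $\bigcup_kO_k$ outside $O_0$ are then open at time $\varepsilon$, and there is an infinite open cluster. Hence $p_c(K)\le1/2+D\varepsilon$.
\end{proof}

\paragraph{Ends.}
Percolation in one part of a manifold is enough, so we can localize the assumption.

\begin{result}{Plain End Corollary}
If $M$ has a plain end, then every nonamenable triangulation of $M$ with bounded degree has $p_c\le1/2$.
\end{result}
\begin{proof}
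Let $Q$ and $U$ be as in the definition, and let $Q'$ be a finite union of $d$-simplices that contains $Q$ in its interior. The remaining $d$-simplices form a complex with finitely many components, each inside $U$ or disjoint from $U$. At least one of them, $K\subseteq U$, is infinite. The complex $F=K\cap Q'$ is finite, and $K-F$ is open in $U$. In the exact sequence
\[
 H^1_c(K-F)\to H^1_c(K)\to H^1(F),
\]
the first map factors through $H^1_c(U)\simeq H_{d-1}(U)$. Hence $H^1_c(K)$ has finite rank. Within $K$, the boundary of a finite non-empty set $S$ has at least $\max\{1,\,h|S|-D|F|\}$ vertices, where $h$ and $D$ refer to the triangulation of $M$. So $K$ is nonamenable, and the theorem applies to it.
\end{proof}

\section{Layers}\label{sec:layers}

We now prepare the lower bound by thickening a surface almost without lowering its threshold. A stack of equal lattices would not do, since paths gain by changing layers. We use layers at widely separated scales instead. A detour through the finer layers then connects only coarse vertices that are already adjacent.

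\paragraph{Bad vertices.}
Let $X$ be a triangulated surface, possibly with boundary, let $X'$ be its barycentric subdivision, and let $\Delta^m$ be the $m$-simplex. For a vertex $v$ of $X$ and a point $w\in X\times\Delta^m$, write $w_v$ for the barycentric coordinate at $v$ of the projection of $w$ to $X$. Consider percolation on a triangulation that refines the product cells of $X\times\Delta^m$. We call $v$ \emph{bad} if an open path joins vertices $w$ and $w'$ with $w_v\ge1/3$ and $w'_v=0$. We may stop the path when the coordinate first vanishes, so this event depends only on the vertices that project to the closed star of $v$.

\begin{result}{Layer Lemma}
Let $p<1/2$, $\delta>0$, $m\ge0$, and suppose $X$ has degrees at most $D$. Then $X'\times\Delta^m$ has a simplicial subdivision for which each vertex of $X$ is bad with probability at most $\delta$. The number of simplices per cell is bounded in terms of $p$, $\delta$, $m$, and $D$.
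\end{result}
\begin{proof}
We use induction on $m$. Let $Z$ be obtained from $X'$ by the standard subdivision of each triangle into $N^2$ triangles, with $N\ge50$ chosen below. Its degrees are at most $\max\{2D,6\}$. The barycentric coordinates of $X$ and of $X'$ vary by at most $1/N$ on each triangle of $Z$. Fix a vertex $v$ of $X$.

\emph{One layer.} Let $E_v$ be the event that an open path of $Z$, with all its vertices in the closed star of $v$, joins two vertices at distance at least $N/6$. Such a path contains a vertex $u$ whose barycentric coordinates in $X'$ are all at most $19/20$. Otherwise, it would stay within distance $N/20$ of a single vertex of $X'$. Two coordinates of $u$ are then at least $1/40$. The ball of radius $\lfloor N/50\rfloor$ around $u$ thus lies in the one or two triangles of $X'$ that contain the corresponding edge, and there $Z$ is a convex piece of the triangular lattice. The path leaves this ball. There are $O(DN^2)$ choices for $u$, so by Kesten's theorem we can choose $N$ such that $E_v$ has probability at most $\delta/2$, for every $v$. For $m=0$, the triangulation $Z$ proves the claim.

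\emph{Adding a layer.} For $m\ge1$, view $\Delta^m$ as the cone with apex $e$ over $\Delta^{m-1}$. Triangulate the \emph{bottom}, $Z\times\Delta^{m-1}$, by the inductive hypothesis applied to the surface $Z$. We choose its error so small that, with probability at least $1-\delta/2$, no vertex of $Z$ in the closed star of $v$ is bad. Triangulate the \emph{top}, $Z\times\{e\}$, as $Z$.

For a simplex $\tau$ of $Z$, the \emph{dual cell} $\tau^*$ consists of the points at which the coordinate of every vertex of $\tau$ is a largest coordinate. It is a subcomplex of $Z'$, so $\tau^*\times\Delta^{m-1}$ is a subcomplex of the bottom. We fill the space between top and bottom with the joins of $\tau\times\{e\}$ and the bottom simplices in $\tau^*\times\Delta^{m-1}$, for all $\tau$. Each join lies in a cell of $Z\times\Delta^m$, and the resulting family is closed under taking faces.

To see that this is a triangulation, take a point $(x,\,te+(1-t)y)$ with $0<t<1$ and $y\in\Delta^{m-1}$. We need a unique representation $x=ta+(1-t)b$ in which $b$ lies in the dual cell of the smallest simplex containing $a$. In the barycentric coordinates of $Z$, this condition says that
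\[
 ta_z=\max\{x_z-\theta,0\},\qquad(1-t)b_z=\min\{x_z,\theta\}
\]
for some $\theta$ and all vertices $z$. The equation $\sum_z\max\{x_z-\theta,0\}=t$ has exactly one solution, and it is positive. So the representation exists and is unique. The number of simplices per cell is bounded, as required.

\emph{Detours.} Suppose $E_v$ does not occur in the top, and no vertex of $Z$ in the closed star of $v$ is bad for the bottom. This has probability at least $1-\delta$. We show that $v$ is then not bad. Assume there is an open path from $w$ to $w'$ over the closed star of $v$, with $w_v\ge1/3$ and $w'_v=0$.

A bottom neighbor of a top vertex $z$ has $z$-coordinate at least $1/3$. Since $z$ is not bad, a run of the path through the bottom that begins or ends next to $z$ has positive $z$-coordinate throughout. If the run connects top vertices $z$ and $z'$, then both coordinates are positive along it, so $z$ and $z'$ are equal or adjacent. The path cannot lie entirely in the bottom. If it did, it would stay over the open star of a vertex $z$ with $w_z\ge1/3$, where the $v$-coordinate varies by at most $2/N$. Its top vertices therefore form an open walk in $Z$, from $v$-coordinate at least $1/3-1/N$ to at most $1/N$. The ends of this walk are at distance at least $N/6$, so $E_v$ occurs, which is a contradiction.
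\end{proof}

\paragraph{Decay.}
For each vertex $w$ of this triangulation, choose a vertex $\nu(w)$ of $X$ at which $w$ has a largest coordinate.

\begin{result}{Decay Lemma}
Apply the Layer Lemma with $\delta=(2D)^{-(D^2+1)}$, and let $v$ be a vertex of $X$ and $\ell\ge3$ an integer. The probability that an open path joins some $w$ with $\nu(w)=v$ to some $w'$ with $\nu(w')$ at distance at least $\ell$ from $v$ in $X$ is at most $2^{-\ell}$. In particular, almost surely all open clusters are finite.
\end{result}
\begin{proof}
The map $\nu$ sends adjacent vertices to equal or adjacent vertices, so the path maps to a walk in $X$. Each vertex of this walk is at distance at least $2$ from $\nu(w)$ or from $\nu(w')$. Its coordinate thus vanishes at $w$ or at $w'$, which makes it bad. We get a self-avoiding path of bad vertices that starts at $v$ and has $\ell$ edges. There are at most $D^\ell$ candidates. Each contains at least $\ell/(D^2+1)$ vertices with pairwise disjoint closed stars, and these are bad independently. The probability is at most $D^\ell(2D)^{-\ell}$.
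\end{proof}

\section{Fins}\label{sec:fins}

This section proves our second result. We stretch the manifold so that its own topology cannot carry an infinite cluster. We then make it nonamenable by attaching fins, which are thickened hyperbolic sectors.

\begin{result}{Lower Bound Theorem}
Let $M$ be an open manifold of dimension $d\ge2$ that has a triangulation of bounded degree. For every $p<1/2$, it has a nonamenable triangulation of bounded degree with $p_c\ge p$.
\end{result}

The proof takes five steps. In all of them, \emph{bounded} means bounded in terms of $p$, $d$, and the degrees of the given triangulation. We write $\Delta=\Delta^{d-1}$.

\paragraph{Levels.}
Let $f$ be the graph distance from a fixed vertex of the given triangulation, extended linearly over the simplices. For integers $L_j\ge3$, cut all simplices along the level sets $f=j+i/L_j$, with $j\ge0$ and $0\le i<L_j$. Let $T$ be the barycentric subdivision of the resulting complex of convex polytopes. Its degrees are bounded, whatever the $L_j$ are.

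Number the slabs between consecutive cuts in increasing order. The \emph{level} of a $d$-simplex of $T$ is the number of the highest slab that contains it. Simplices whose levels differ by at least $2$ are disjoint. Let $q_i$ be the number of $d$-simplices at level $i$. For the $L_j-2$ inner slabs between $j$ and $j+1$, this number has a common value, $r_j\ge1$, which does not depend on $L_j$. Choosing $L_j=2+(j+1)^{r_j}$, we get
\begin{equation}\label{eq:diverge}
 \sum_i c^{\,q_i}\ \ge\ \sum_j\bigl((j+1)c\bigr)^{r_j}\ =\ \infty\qquad\text{for every }c>0 .
\end{equation}

\paragraph{Tubes.}
The dual graph of $T$ is infinite and connected. Choose a maximal family of disjoint rays in it. By K\"onig's lemma, the rest of the graph has only finite components. Take a spanning tree of each and attach it by one edge to a ray. Now walk along each ray, making a round trip through every attached tree. Together, these walks visit each $d$-simplex at least once and at most $d+2$ times, and they cross each $(d-1)$-simplex at most twice. They can be drawn as disjoint simple curves. For $d\ge3$, this follows from general position. For $d=2$, we let each round trip follow the boundary of a thin neighborhood of its tree.

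Thicken the curves to disjoint piecewise linear \emph{tubes}, $[0,\infty)\times\Delta$, such that $[k,k+1]\times\Delta$ lies in the $k$-th simplex of the walk. Finitely many local models suffice for this. Indeed, order the vertices of $T$ and fix two disjoint copies of $\Delta$, in standard position, inside each $(d-1)$-simplex. The tubes are to pass through these copies, with affine parametrization. Within a $d$-simplex, there are only finitely many patterns in which the copies need to be connected. We realize each pattern once, using regular neighborhoods of arcs and the disc theorem \cite{RoSa72}.

\paragraph{Attaching the fins.}
A tube is homeomorphic to a half-space with boundary
\[
 \Sigma=(\{0\}\times\Delta)\cup([0,\infty)\times\partial\Delta).
\]
Replacing each tube by the \emph{fin} $\Sigma\times[0,\infty)$ therefore does not change the homeomorphism type of $M$. We write $x$ for the coordinate along the tube and $y$ for the new coordinate, which we call the \emph{height}. With $X$ the quadrant of all $(x,y)$, the fin is the part of $X\times\Delta$ that lies in $X\times\partial\Delta$ or over the half-line $x=0$.

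Tile $X$ with the rectangles $[a2^{-y},(a+1)2^{-y}]\times[y,y+1]$, for integers $a,y\ge0$. Cut each into three triangles by joining the midpoint of its upper side to its two lower corners. This triangulation has bounded degree. Triangulate $X\times\Delta$ as in the Decay Lemma. The fin is a subcomplex, so the conclusions of that lemma hold for it.

It remains to triangulate the \emph{core}, which is $M$ minus the interiors of the tubes. Cut each $d$-simplex of $T$ by a bounded number of hyperplanes, so that the tubes, and the simplices that the fins induce on their boundaries, become unions of cells. Overlay the cuts on common faces, and star the cells in the order of increasing dimension. On each $\Sigma$, this refines the triangulation of the fin. We connect the two by inserting a collar, $\Sigma\times[-1,0]$, and starring its prisms in the order of increasing dimension. Altogether, we obtain a triangulation $G$ of $M$ with bounded degree.

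For a $d$-simplex $\sigma$ of $T$, define its \emph{block} as its part of the core, together with the parts of the collars and fins that lie over the tube segments in $\sigma$. The blocks are subcomplexes that cover $G$, and disjoint simplices have disjoint blocks. Each block consists of a bounded number of \emph{low} vertices, namely those in the core and the collars, and of at most $d+2$ \emph{strips}, $k\le x\le k+1$, of fins.

\paragraph{Nonamenability.}
Call a vertex of a fin a \emph{node} if it is the product of the upper midpoint of a rectangle with a vertex of $\Delta$. Passing to the two rectangles directly above, we organize the nodes into disjoint binary trees. Every simplex of $T$ is visited by a tube. Hence there is a bounded $r$ such that every vertex of $G$ is within distance $r$ of a node, and every node is within distance $r$ of its two children.

Let $S$ be a finite set of vertices, and let $D$ bound the degrees of $G$. At least $|S|/D^{r+1}$ nodes lie within distance $r$ of $S$. Choose $\ell$ with $2^\ell\ge2D^{r+1}$. These nodes have at least $2|S|$ descendants in generation $\ell$, all within distance $R=r(\ell+1)$ of $S$. At most $D^R|\partial S|$ vertices outside $S$ are this close to $S$. It follows that $h(G)\ge D^{-R}$.

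\paragraph{Absence of percolation.}
Consider a strip, $k\le x\le k+1$. In $X$, the vertex $(k,y)$ has distance at least $y/2$ from the side $x=k+1$. Indeed, a shorter path stays above height $y/2$ and advances by less than $(y/2)2^{-y/2}<1$. By the Decay Lemma, the probability that an open path crosses the strip from a vertex $w$ on the side $x=k$, with $\nu(w)$ at height at least $6$, is at most $\sum_{y\ge6}2^{-y/2}<1/2$. Only a bounded number of other vertices lie on this side.

Call a block \emph{sealed} if its low vertices are closed and none of its strips contains an open path between its two sides. By Harris' inequality, each block is sealed with probability at least some constant $c>0$, and all blocks at level $i$ are sealed with probability at least $c^{q_i}$. For levels of the same parity, these events are independent. By \eqref{eq:diverge} and the Borel--Cantelli lemma, almost surely infinitely many levels are sealed.

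No open path leads from a block below a sealed level $i$ to a block above it. A shortest such path would lie in the blocks at level $i$. It avoids the low vertices, so it lies in one fin, within a maximal run of consecutive strips at level $i$. It starts on a side of this run that borders level $i-1$ and ends on the other side, which borders level $i+1$. It therefore crosses a strip, which is impossible.

Every open cluster is thus contained in finitely many blocks. If it were infinite, then removing its finitely many low vertices would leave an infinite open cluster in a fin, contrary to the Decay Lemma. Hence $p_c(G)\ge p$, which proves the Lower Bound Theorem.\hfill$\square$

\medskip
Together with the Plain End Corollary, this gives the value announced in the introduction.

\begin{result}{Manifold Theorem}
Let $M$ be an open manifold of dimension $d\ge2$ that is smooth or, more generally, has a triangulation of bounded degree. Then $p_c(M)\ge1/2$, with equality if $M$ has a plain end. In particular, $p_c(M)=1/2$ whenever $H_{d-1}(M)$ has finite rank, and $p_c(\R^d)=1/2$.
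\end{result}

\section{Surfaces}\label{sec:surfaces}

In two dimensions, we can also evaluate the remaining cases. We use the classification of open surfaces \cite{Ric63}. It says that an open surface is determined by its genus, its orientability class, and the triple $E\supseteq E'\supseteq E''$. Here $E$ is the space of ends, which embeds as a closed subset of the Cantor set, and $E'$ and $E''$ are the closed subsets of non-planar and of non-orientable ends.

\begin{result}{Surface Theorem}
An open surface $M$ has $p_c(M)=1/2$ if it has an isolated planar end, and $p_c(M)=1$ otherwise.
\end{result}
\begin{proof}
An isolated planar end has an annulus as a neighborhood, so the first claim follows from the Manifold Theorem. Assume now that all isolated ends belong to $E'$.

Represent $E$ as the space of ends of a rooted tree in which every vertex has one or two children. Suppress each vertex with one child, unless its descendants form a ray. What remains consists of branching vertices and of one pendant ray for each isolated end. Replace each pendant ray by a copy of the graph $H$ of the $7$-regular triangulation of the plane, which is one-ended and nonamenable. The resulting graph, $\Gamma$, has bounded degree and end space $E$. If a finite set $S$ has $s_0$ branching vertices and $s_1$ vertices in copies of $H$, then $|\partial S|\ge h(H)s_1$. Counting children gives $|\partial S|\ge s_0-s_1$. Hence $\Gamma$ is nonamenable.

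Replace each vertex of $\Gamma$ by a sphere with holes and each edge by a cylinder, gluing them to an orientable surface. The ends of the copies of $H$ are then non-planar. Add a handle at every branching vertex that has an end of $E'$ below it, and a cross-cap at every one that has an end of $E''$ below it. Also add a cross-cap at every vertex of each copy of $H$ whose end is in $E''$. Since $E'$ and $E''$ are closed, this realizes the given triple. Finitely many further handles or cross-caps at one vertex adjust the genus and the orientability class. The surface is now homeomorphic to $M$.

There are finitely many types of vertex pieces. We triangulate each type once, with disjoint $3$-cycles as boundary circles. We triangulate each cylinder with $L$ interior $3$-cycles, such that edges join only equal or consecutive cycles. The resulting graph has bounded degree and is quasi-isometric to $\Gamma$, so it is nonamenable \cite{LyPe16}. An open path can cross a cylinder only if each of its $L$ cycles has an open vertex. These events are independent for different cylinders and have probability $(1-(1-p)^3)^L$. For any $p<1$, we can make this less than the reciprocal of the maximum degree of $\Gamma$. Counting paths in $\Gamma$ then excludes an infinite cluster.
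\end{proof}

The last paragraph of the proof works in every dimension. Applied to the binary tree, it shows that the complement of the standard Cantor set in the $d$-sphere has critical probability $1$.

\section{Discussion}\label{sec:disc}

For manifolds with a plain end, the critical probability depends neither on the dimension nor on any finer topology. The upper bound holds because an island has few shores and a triangle has two vertices of the same color. The lower bound holds because the extra dimensions can be filled with layers at separated scales. Several questions remain.
\begin{itemize}
\item Is the supremum attained? For the plane it is not \cite{Pla26}. Our sprinkling argument does not decide whether every nonamenable triangulation of $\R^3$ with bounded degree has $p_c<1/2$.
\item Can a manifold of dimension at least $3$ without a plain end have $1/2<p_c(M)<1$?
\item Our fins are two-dimensional on a large scale. What is the supremum of the thresholds of triangulations that are bi-Lipschitz equivalent to Euclidean or to hyperbolic $d$-space?
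\end{itemize}

\end{document}
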